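\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Cu}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Mgn}{\mathcal{M}_{g,n}}
\newcommand{\Mgnb}{\overline{\mathcal{M}}_{g,n}}
\newcommand{\Eff}{\overline{\operatorname{Eff}}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\area}{area}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

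\title{Effective divisors in $\Mgn$ and a Gauss--Bonnet inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $g\geq5$ and small $c_i\geq 0$ we show that $\sum c_i\psi_i-\lambda$ is pseudo-effective on $\Mgn$ if and only if $\sum\sqrt{1+12c_i}\geq 2g-2+n$. For large $n$ this determines an open, round piece of the boundary of the pseudo-effective cone of $\Mgnb$. For arbitrary $n$ and $c_i\geq0$ we prove the same criterion up to an error $O(g/\log g)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For $g\geq3$ the space $\Pic(\Mgn)\otimes\RR$ has basis $\lambda,\psi_1,\dots,\psi_n$. Let $\Eff(\Mgn)$ be the closed cone spanned by the effective divisors, and call its elements pseudo-effective. This cone records which coefficients of $\lambda$ and the $\psi_i$ can occur in an effective divisor on $\Mgnb$, whatever the boundary coefficients may be. It contains the basis elements, so the basic question is how negative the coefficient of $\lambda$ can be. This is a pointed analogue of the slope problem for $\Mb_g$.

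The strata of abelian differentials give many divisors with negative $\lambda$ coefficient, and Mullane~\cite{M1} computed large families of their classes as part of a search for extremal divisors. In this paper we use differentials in the opposite direction, to bound all effective divisors at once. The bound comes from the Gauss--Bonnet formula: a flat metric in genus $g$ with cone angles $2\pi b_1,\dots,2\pi b_n$ has $\sum b_i=2g-2+n$.

\begin{thm}[The Gauss--Bonnet criterion]\label{thm:main}
For every $g\geq5$ there is an $\epsilon(g)>0$ with the following property. For all $n$ and all real $0\leq c_i\leq\epsilon(g)$, the class $\sum_{i=1}^nc_i\psi_i-\lambda$ lies in $\Eff(\Mgn)$ if and only if
\begin{equation}\label{GB}
\sum_{i=1}^n\sqrt{1+12c_i}\ \geq\ 2g-2+n.
\end{equation}
\end{thm}

When $n$ is large, the hypersurface where equality holds passes through this range of coefficients.

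\begin{thm}[Many marked points]\label{thm:cone}
Let $g\geq5$ and let $n$ be sufficiently large in terms of $g$.
\begin{enumerate}
\item The $S_n$-invariant part of $\Eff(\Mgn)$ is spanned by
\[
\lambda\qquad\text{and}\qquad (g-1)(g-1+n)\sum_{i=1}^n\psi_i-3n^2\lambda .
\]
\item There is an open subset of $\Pic(\Mgnb)\otimes\RR$, meeting the boundary of $\Eff(\Mgnb)$, in which a class $\sum c_i\psi_i-t\lambda+(\text{boundary classes})$ is pseudo-effective if and only if
\[
\sum_{i=1}^n\sqrt{t+12c_i}\ \geq\ (2g-2+n)\sqrt t .
\]
\item The cones $\Eff(\Mgn)$ and $\Eff(\Mgnb)$ have uncountably many extremal rays.
\end{enumerate}
\end{thm}

In large genus the criterion is asymptotically correct for every $n$, with no smallness assumption. Write $H_m=1+\frac12+\dots+\frac1m$.

\begin{thm}[Any number of marked points]\label{thm:asym}
Let $g\geq3$, $n\geq1$ and $c_i\geq0$. If \eqref{GB} holds, then $\sum c_i\psi_i-\lambda$ lies in $\Eff(\Mgn)$. Conversely, if this class lies in $\Eff(\Mgn)$, then
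\[
\sum_{i=1}^n\sqrt{1+12c_i}\ \geq\ 2g-2+n-\frac{28g}{\log 2g}.
\]
For $n=1$, the least $c$ with $c\psi-\lambda\in\Eff(\M_{g,1})$ satisfies
\[
\frac{g(g-1)}3-\frac{(g-1)(2g-1)}{3H_{2g-2}}\ \leq\ c\ \leq\ \frac{g(g-1)}3 .
\]
\end{thm}

Thus the optimal coefficient on $\M_{g,1}$ is asymptotic to $g^2/3$, whereas the Weierstrass divisor has coefficient $g(g+1)/2$. We do not know whether the error term can be removed for all $n$ in large genus. The constant $\epsilon(g)$ produced by our proof is very small.

The sufficiency of \eqref{GB} is known. It follows from the Hodge index theorem (see~\cite{HM} for one marked point), and the classes giving equality are the pullbacks of the theta class computed by Hain~\cite{Hain} and by Grushevsky and Zakharov~\cite{GZ}. What is new is the necessity.

To explain the method, suppose a stratum of $k$-differentials with zeros of orders $k(b_i-1)$ contained a complete curve. By the relations in~\cite{Chen}, the degrees of $\psi_i$ and $12\lambda$ on it would be proportional to $1/b_i$ and $\sum(b_i-1/b_i)$. A Zariski dense collection of such curves for each $b$ would give \eqref{GB}. But no complete curve is known in any stratum of holomorphic differentials~\cite{M4}. We therefore construct curves along which the zeros do collide, but rarely. The construction, in Sections~\ref{sec:zeros} and~\ref{sec:balanced}, uses the signature of the area form of a flat surface and semistability with respect to a movable class.

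The difficulty is that we have no bound on the coefficient of a given divisor along the locus where two points collide. In Section~\ref{sec:diag} we restrict the divisor to deeper and deeper diagonals. Our curves force its pole order to grow at each step, and this eventually contradicts the subadditivity of pole orders. The construction needs one initial inequality on $\M_{g,2}$. It comes from an evaluation of Hodge integrals in Section~\ref{sec:hodge}, which also gives Theorem~\ref{thm:asym}.

Earlier work in positive genus has mostly produced individual divisors and rays. Logan~\cite{Logan} and M\"uller~\cite{Muller} computed classes of pointed Brill--Noether and theta divisors, which are placed among the strata in~\cite{M1}. Farkas and Verra~\cite{FV} found extremal divisors for $n$ close to $g$. Infinitely many extremal divisors were found by Chen and Coskun~\cite{CC} for $g=1$, $n\geq3$, and by Mullane~\cite{M2} for $g\geq2$, $n\geq g+1$. Mullane~\cite{M3} then showed that $\Eff(\Mgnb)$ is not polyhedral for $g,n\geq2$, by studying the face dual to the fibre of a forgetful map. For genus zero see~\cite{CLTU,Braun}, and for the slope of $\Mb_g$ in large genus see~\cite{BG}. The use of products of nef tautological classes to bound effective divisors is due to Pandharipande~\cite{Pand}.

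\section{Preliminaries}

\subsection{Divisor theory}
We work over $\CC$ with $g\geq3$, and Picard groups have real coefficients. For a finite set $I$, let $\Cu^I$ be the fibre power of the universal curve over $\M_g$. It parameterises smooth curves with points $x_i$, $i\in I$, which may coincide. By~\cite{AC}, $\Pic(\Cu^I)$ has a basis consisting of $\lambda$, the cotangent classes $K_i$ and the diagonals $\Delta_{ij}$. The complement of the diagonals is $\M_{g,I}$, on which $K_i=\psi_i$.

A linear functional on $\Pic(\Cu^I)$ or $\Pic(\M_{g,I})$ will be called a \emph{nef curve} if it is non-negative on all effective divisors.

\subsection{Theta classes}
Let $\pi$ be the universal curve over $\Cu^I$ and $K$ its relative canonical class. For $a\in\RR^I$ with $\sum a_i=2g-2$ put
\[
\Theta_a=-\pi_*\Big(\big(K-\sum a_ix_i\big)^2\Big)=\sum_i(a_i^2+2a_i)K_i-12\lambda-2\sum_{i<j}a_ia_j\Delta_{ij}.
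\]
On $\M_{g,I}$ this is $\sum(b_i^2-1)\psi_i-12\lambda$, where $b_i=1+a_i$. The following fact is standard.

\begin{lem}\label{lem:theta}
If $N$ is a positive integer and all $Na_i$ are integers, then $N^2\Theta_a+\lambda$ is semiample on $\Cu^I$.
\end{lem}

\begin{proof}
Pass to a level cover carrying the theta characteristics $\vartheta$ and the $l$-torsion line bundles $\tau$. Put $L=\vartheta\otimes\tau\otimes\OO(NK-\sum Na_ix_i)$. By Grothendieck--Riemann--Roch, $(\det R\pi_*L)^{-1}$ has class $\frac12(N^2\Theta_a+\lambda)$. Its canonical section vanishes exactly where $h^0(L)>0$. Torsion points are dense in every Jacobian, so by Noetherianity these sections have no common zero when $l$ is sufficiently divisible. Semiampleness descends from the cover by taking norms.
\end{proof}

\subsection{Test curves}\label{sec:test}
By a \emph{family} we mean a semistable genus $g$ fibration $f:S\to B$ of a smooth surface over a smooth projective curve, together with a positive integer $\nu$. The base may be disconnected. All intersection numbers are divided by $\nu$. We write $K=K_{S/B}$, and $\delta$ for the number of nodes in the fibres divided by $\nu$. In a numerical equivalence, $tF$ stands for the pullback of some $\RR$-divisor of degree $t\nu$ on $B$. After a base change of degree $d$ we take the minimal resolution and replace $\nu$ by $d\nu$. This does not change $\delta$, $K^2$, or the numbers $K\cdot x_i$ and $x_i\cdot x_j$ for sections $x_i$.

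The numbers $K^2$, $K\cdot x_i$ and $x_i\cdot x_j$ are the degrees on $B$ of classes on $\Mb_{g,I}$, pulled back from $\Mb_g$, $\Mb_{g,1}$ and $\Mb_{g,2}$ respectively. These classes extend $12\lambda$, $K_i$ and $\Delta_{ij}$, and so give an extension $\overline\Theta_a$ of $\Theta_a$. By the Hodge index theorem, $\overline\Theta_a$ has non-negative degree on every curve meeting $\M_{g,I}$. Hence it is pseudo-effective by~\cite{BDPP}. As the $\psi_i$ are nef, \eqref{GB} is sufficient in Theorems~\ref{thm:main} and~\ref{thm:asym}.

\begin{defn}
A \emph{test sequence} is a sequence of families with sections $x_i$, $i\in I$, such that:
\begin{enumerate}
\item $\delta\to0$, and the numbers $K^2$, $K\cdot x_i$, $x_i\cdot x_j$ converge;
\item for every proper closed subset of $\Cu^I$ defined over $\QQ$, only finitely many members have a component of the base mapping into it.
\end{enumerate}
Its \emph{limit} is the functional sending $12\lambda$, $K_i$, $\Delta_{ij}$ to the limits in (1).
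\end{defn}

When we state a numerical equivalence along a test sequence, the coefficients may vary with the member. We require them to converge, and we display their limits.

\begin{defn}
Let $\sum w_i=2g-2$. A functional $\gamma$ on $\Pic(\Cu^I)$ is \emph{balanced}, with \emph{weights} $w_i$ and \emph{degree} $\eta$, if
\begin{align}
(1+w_i)\,\gamma(K_i)&=\eta+\sum_{j\neq i}w_j\,\gamma(\Delta_{ij})\qquad\text{for all }i,\label{B1}\\
\gamma(12\lambda)&=(2g-2)\eta+\sum_iw_i\,\gamma(K_i).\label{B2}
\end{align}
\end{defn}

These equations imply $\gamma(\Theta_w)=0$.

\begin{lem}\label{lem:limit}
The limit of a test sequence is a nef curve. If $K\equiv\sum w_ix_i+V+\eta F$ along the sequence, with $V$ effective and vertical, then the limit is balanced with weights $w_i$ and degree at least $\eta$.
\end{lem}

\begin{proof}
The generators of $\Pic(\Cu^I)$ are defined over $\QQ$, so it is enough to consider effective divisors defined over $\QQ$. Pull such a divisor back to the preimage of $\M_g$ in $\Mb_{g,I}$ and take the closure. The result has non-negative degree on almost all members. Its class differs from the extension described above by a fixed combination of divisors lying over the boundary of $\Mb_g$, and these have degree $O(\delta)$. This proves the first claim.

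Write $V=V_0+tF$, where $t\geq0$ and $V_0$ is effective and contains no whole fibre. In a given fibre, let $G$ be the sum of the components whose multiplicity in $V_0$ exceeds a given number. Before division by $\nu$, the number $-V_0\cdot G$ is the sum of the drops in multiplicity across the nodes joining $G$ to the rest of the fibre. It also equals $(\sum w_ix_i-K)\cdot G\leq\sum|w_i|$. So the multiplicity changes by a bounded amount across each node, and $V_0\cdot K$ and $V_0\cdot x_i$ are $O(\delta)$. Now intersect the relation with $x_i$ and with $K$, and use $x_i^2=-K\cdot x_i$.
\end{proof}

\subsection{Movable classes and semistability}\label{sec:mov}
A curve class $\alpha$ on a smooth projective variety is \emph{movable} if it is non-negative on effective divisors. By~\cite{BDPP} it is then a limit of positive rational combinations of curves that move in covering families.

The slope of a torsion-free sheaf $\mathcal V$ is $\alpha\cdot c_1(\mathcal V)/\operatorname{rk}\mathcal V$. We use two results of Greb, Kebekus and Peternell~\cite[\S2, \S4]{GKP}, valid for every movable class. First, $\mathcal V$ has a unique largest subsheaf of maximal slope, which is saturated and semistable. Second, reflexive tensor products of semistable sheaves are semistable. In particular, suppose $\mathcal V$ is semistable of slope $\mu$ and $L$ is a line bundle. If there is a non-zero map $\Sym^j\mathcal V\otimes\Sym^{k}\mathcal V\to L$ defined outside codimension two, then $\alpha\cdot L\geq(j+k)\mu$.

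Projective bundles always parameterise lines.

\section{Nef curves from Hodge integrals}\label{sec:hodge}

In this section the marked points are labelled $0,\dots,n$, where $n\geq0$, and $\chi=2g-1+n$. On $\Mb_{g,n+1}$ consider
\[
\Lambda=\lambda_g\lambda_{g-1}\psi_1\cdots\psi_n,\qquad T_b=\frac12\Big(\sum_{i=0}^nb_i^2\psi_i-\kappa_1\Big),\qquad P(b)=\int\Lambda\, e^{T_b}.
\]
Here $\kappa_1$ is the Arbarello--Cornalba class, equal to $12\lambda+\sum\psi_i$ on the interior.

As in~\cite{BSZ}, the point of the class $\Lambda$ is that it vanishes on every boundary divisor. Indeed $\lambda_g\lambda_{g-1}$ vanishes over the boundary of $\Mb_g$~\cite{Faber}. A rational tail with $j$ marked points has $j-2$ moduli and carries at least $j-1$ of the $\psi$ classes. Hence
\[
\gamma_b(D)=\frac1{(g-2)!}\int\Lambda\, T_b^{g-2}D
\]
defines a functional on $\Pic(\M_{g,n+1})$. Since $P(b)=\int\Lambda T_b^{g-1}/(g-1)!$, we have
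\begin{equation}\label{eq:gammaP}
b_i\,\gamma_b(\psi_i)=\frac{\partial P}{\partial b_i},\qquad \gamma_b(2T_b)=2(g-1)P.
\end{equation}

\begin{prop}\label{prop:nef}
If $\sum b_i=\chi$, then $\gamma_b$ is a nef curve.
\end{prop}

\begin{proof}
By continuity we may assume $b$ is rational. On the interior $2T_b=\Theta_a$ with $a_i=b_i-1$. By Lemma~\ref{lem:theta} there are a smooth projective generically finite cover of $\Mb_{g,n+1}$ and a nef class on it that differs from $2T_b+\lambda/N^2$ by divisors lying over the boundary. These divisors are killed by $\Lambda$. The Hodge bundle and the $\psi_i$ are nef. So the positivity theorem of Fulton and Lazarsfeld~\cite[\S8.3]{Laz} gives
\[
\int\Lambda\,(2T_b+\lambda/N^2)^{g-2}D\geq0
\]
for every effective $D$. Let $N\to\infty$.
\end{proof}

\begin{prop}\label{prop:res}
Up to a positive factor depending only on $g$ and $n$,
\[
P(b)=\res_{x=0}\ \frac{\cosh b_0x}{\sinh^\chi x}\prod_{i=1}^n\frac{\sinh b_ix}{b_i}.
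\]
\end{prop}

\begin{proof}
Faber's intersection formula (see~\cite{GP,LX,BS}) states that, for a constant $C_g>0$,
\[
\int_{\Mb_{g,m}}\lambda_g\lambda_{g-1}\prod\psi_i^{d_i}=C_g\,\frac{(2g-3+m)!}{\prod(2d_i-1)!!}
\]
when $\sum d_i=g-2+m$ and all $d_i\geq1$. It remains true when one exponent is zero, with $(-1)!!=1$. This follows by induction from the string equation, because the other exponents satisfy $\sum(2d_i-1)=2g-3+m$.

We may therefore substitute $x^{2d}/(2d-1)!!$ for $\psi^d$. This sends $e^{b^2\psi/2}$ to $\cosh bx$ and $\psi e^{b^2\psi/2}$ to $x\sinh(bx)/b$. By~\cite{KMZ}, inserting $e^{-\kappa_1/2}$ amounts to adding $j$ points, each with the insertion $\psi(1-e^{\psi/2})$, and summing over $j$ with weight $1/j!$. Hence $P(b)/C_g$ is the coefficient of $x^{2(g-1+n)}$ in
\[
\cosh b_0x\,\prod_{i=1}^n\frac{x\sinh b_ix}{b_i}\ \sum_{j\geq0}\frac{(\chi-1+j)!}{j!}\Big(1-\frac{\sinh x}{x}\Big)^j .
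\]
The last sum equals $(\chi-1)!\,(x/\sinh x)^\chi$.
\end{proof}

\subsection{One and two marked points}
The substitution $z=e^{2x}$ gives
\begin{equation}\label{eq:binom}
\res_{x=0}\frac{e^{\beta x}}{\sinh^mx}=\frac1{(m-1)!}\prod_{j=1}^{m-1}(\beta+m-2j).
\end{equation}
At $\beta=m$ this is positive and has logarithmic derivative $H_{m-1}/2$. With one marked point and $b_0=2g-1$, equation \eqref{eq:gammaP} therefore gives $\gamma_b(\psi)>0$ and
\begin{equation}\label{eq:one}
\frac{\gamma_b(12\lambda)}{\gamma_b(\psi)}=4g(g-1)-\frac{4(g-1)(2g-1)}{H_{2g-2}}.
\end{equation}
This proves the last statement of Theorem~\ref{thm:asym}.

The next result is the only place where $g\geq5$ is needed.

\begin{prop}\label{prop:two}
For $g\geq5$, the functional on $\Pic(\M_{g,2})$ with value $1$ on both $\psi$ classes and $4g-4$ on $12\lambda$ lies in the interior of the cone of nef curves.
\end{prop}

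\begin{proof}
For $b_0=b_1=b$, the function $P$ is proportional to $b^{-1}\res(e^{2bx}/\sinh^{2g}x)$. Its logarithmic derivative at $b=g$ is $H=H_{2g-1}-1/g$. By \eqref{eq:gammaP},
\begin{equation}\label{eq:two}
\frac{\gamma_b(12\lambda)}{\gamma_b(\psi_0+\psi_1)}=g^2-1-\frac{2g(g-1)}{H}.
\end{equation}
This exceeds $2g-2$ exactly when $(1-1/g)H>2$. The left side of this inequality increases with $g$ and exceeds $2.1$ at $g=5$. After symmetrising we obtain a nef curve with values $(1,1,r)$ on $(\psi_0,\psi_1,12\lambda)$, where $r>4g-4$.

On a general fibre $C\times C$ of $\Mb_{g,2}\to\Mb_g$, the two $\psi$ classes are nef and orthogonal to the diagonal. They give the nef curves $(1,2g-1,0)$ and $(2g-1,1,0)$. These three vectors are linearly independent, and $(1,1,4g-4)$ is a combination of them with positive coefficients.
\end{proof}

\begin{rem}
As a check, \eqref{eq:one} and \eqref{eq:two} both vanish for $g=2$, where $\lambda$ is a boundary class.
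\end{rem}

\subsection{Any number of marked points}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
Only the converse statement remains. Let $\sum c_i\psi_i-\lambda$ be pseudo-effective. Put $b_i=\sqrt{1+12c_i}=1+a_i$, and suppose that $d=2g-2-\sum a_i$ is positive. Set $b_0=1+d$.

The pullback of $12(\sum c_i\psi_i-\lambda)$ to $\M_{g,n+1}$ is $2T_b-(b_0^2-1)\psi_0$. Since $(b_0^2-1)/b_0\geq d$, Proposition~\ref{prop:nef} and \eqref{eq:gammaP} give $d\,\partial P/\partial b_0\leq2(g-1)P$. By parity we may replace $\cosh b_0x$ by $e^{b_0x}$ in Proposition~\ref{prop:res}. We obtain
\begin{equation}\label{eq:d}
d\,\res(xG)\leq2(g-1)\res G,\qquad\text{where}\quad G(x)=\frac{\prod_{i=1}^n(1-e^{-2b_ix})}{(1-e^{-2x})^\chi}.
\end{equation}

In the strip $|\Im x|\leq\pi/2$ the only pole of $G$ is at $0$. The function tends exponentially to $0$ on the left and to $1$ on the right. For real $y$ put $r=e^{-2y}$ and
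\[
h(y)=G\Big(y+\frac{\pi\sqrt{-1}}2\Big)=(1+r)^{-\chi}\prod_{i=1}^n\big(1+e^{-\pi\sqrt{-1}\,a_i}r^{b_i}\big).
\]
Integration around the strip gives
\[
\res G=\frac12-\frac1\pi\int_\RR\Im h\,dy,\qquad
\res(xG)=\frac12\int_\RR(\mathbf 1_{y>0}-\Re h)\,dy-\frac1\pi\int_\RR y\,\Im h\,dy .
\]

For $y\leq0$ we have $|h|\leq(1+r)^{-b_0}\leq e^{2y}$. For $y\geq0$ we have $|h|\leq(1+r)^{1-2g}\leq1$, so
\[
\int_0^\infty(1-\Re h)\,dy\geq\int_0^1\frac{(2g-1)r}{1+(2g-1)r}\,\frac{dr}{2r}=\frac12\log2g .
\]
For $y\geq1$ put $v=\sum(r-r^{b_i})$. Then $\prod(1+r^{b_i})\leq(1+r)^ne^{-v/2}$. The inequality $te^{-t}\leq1-e^{-t}$ gives $2y\sum a_ir^{b_i}\leq v$. Therefore
\[
y\,|\Im h|\leq\pi y\sum a_ir^{b_i}e^{-v/2}\leq\frac\pi2\,ve^{-v/2},\qquad -\frac{dv}{dy}=2v-2\sum a_ir^{b_i}\geq v .
\]
It follows that $\int_1^\infty y|\Im h|\,dy\leq\frac\pi2\int_0^\infty e^{-v/2}dv=\pi$. Altogether
\[
\res G\leq\frac12+\frac{3/2+\pi}{\pi}<2,\qquad
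\res(xG)\geq\frac{\log2g-1}4-\frac{3/4+\pi}{\pi}>\frac{\log2g-6}4 .
\]
If $\log2g\geq14$, then \eqref{eq:d} gives $d\leq16g/(\log2g-6)\leq28g/\log2g$. Otherwise $d\leq2g\leq28g/\log2g$ holds trivially.
\end{proof}

\section{Moving the zeros of a pluricanonical differential}\label{sec:zeros}

The next proposition extends the semipositivity of direct images of adjoint bundles, due to Fujita~\cite{Fujita} and in metric form to Berndtsson~\cite{Bern}, from linear systems to strata. Its proof uses the Hermitian area form on twisted periods studied by Veech~\cite{Veech}.

\begin{prop}\label{prop:zeros}
Let $f:S\to B$ be a family. Let $R$ be an effective $\QQ$-divisor of degree $e>0$ on the fibres, whose horizontal components have coefficients less than $1$. Let $u_1,\dots,u_m\in(0,1]$ be rational numbers with sum $2g-2+e$. Fix $\varepsilon>0$ and a nowhere dense closed subset $Y$ of the $m$th fibre power of $S$ over $B$. Then after a base change there are sections $x_1,\dots,x_m$ and an effective vertical divisor $V$ such that
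\[
K+R+\varepsilon F\equiv\sum u_jx_j+V,
\]
and $(x_1,\dots,x_m)$ maps no component of the base into $Y$.
\end{prop}

\begin{proof}
We may assume that $B$ is connected and $R$ is horizontal. Note that $m>2g-2$. Let $B^\circ\subset B$ be a dense open set over which $f$ is smooth and the support of $R$ is \'etale. Let $U$ be the set of $m$-tuples of distinct points in a fibre over $B^\circ$ which avoid $R$ and do not lie in $Y$.

After clearing denominators, $(x_j)\mapsto K+R-\sum u_jx_j$ defines a map from $U$ to the relative Jacobian. This map is smooth, because $H^0(C,K_C-\sum x_j)=0$ on each fibre $C$. Its image is thus open and contains a torsion point. Hence, for some sufficiently divisible $l$, the locus in $U$ where
\[
l(K+R)|_C\sim\sum lu_jx_j
\]
is non-empty and smooth over $B^\circ$, of total dimension $m-g+1$. Let $X^\circ$ be a component.

There is a quasi-finite map $X^\circ\to\PP(f_*\OO(lK+lR))$. Choose a smooth projective compactification $X$ to which it extends, such that $X\setminus X^\circ$ is a divisor. Let $H$ be the pullback of $\OO(1)$. We claim that $H$ is not big.

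A vector in $H^{-1}$ over a point of $X^\circ$ is a meromorphic $l$-differential $q$ on a fibre $C$. Its area $\int_C|q|^{2/l}$ is finite because the coefficients of $R$ are less than $1$. So $\|q\|=\area(q)^{l/2}$ is a metric on $H^{-1}$ over $X^\circ$. If $q$ is a local generator of $H^{-1}$ near any point of $X$, then its value at that point is not identically zero on the corresponding fibre of $f$, which is reduced. Integrating over a small disc where it has no zero or pole shows that $\area(q)$ is locally bounded away from zero. Thus local sections of $H$ on $X$ have locally bounded norm.

Suppose $H$ is big. Then some $jH-A$, with $j>0$ and $A$ ample, has a non-zero section vanishing on $X\setminus X^\circ$. Give $A$ a metric of positive curvature. The norm of the section tends to zero along $X\setminus X^\circ$, so it has a positive maximum at a point of $X^\circ$. At this point the Levi form of $\log\area(q)$ must be positive definite.

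We show that this happens nowhere. Let $\widehat C$ be the normalised cyclic cover of $C$, possibly disconnected, on which $q$ has a tautological $l$th root $\omega$. This is a holomorphic one-form. Let $\mathbb H\subset H^1(\widehat C,\CC)$ be the eigenspace of the deck group that contains it. The spaces $\mathbb H$ are locally constant, and $[\omega]\in\mathbb H$ varies holomorphically. The form $(\alpha,\beta)=\sqrt{-1}\int\alpha\wedge\bar\beta$ is positive on $\mathbb H^{1,0}$ and negative on $\mathbb H^{0,1}$, and $\area(q)$ is a constant multiple of $(\omega,\omega)$.

The elements of $\mathbb H^{1,0}$ are the square integrable forms $\varphi\omega$ with $\varphi$ meromorphic on $C$. Since $0<u_j\leq1$ and the coefficients of $R$ lie in $(0,1)$, square integrability means that $\varphi$ has at most simple poles at the $x_j$ and no other poles. Hence
\[
\dim\mathbb H^{1,0}=h^0\Big(C,\sum x_j\Big)=m-g+1=\dim X .
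\]
The Levi form of $\log(\omega,\omega)$ on a tangent vector $\xi$ is $(\omega_\xi,\omega_\xi)/(\omega,\omega)$, where $\omega_\xi$ is the projection of $\partial_\xi[\omega]$ to $\omega^\perp$. A positive definite subspace of $\omega^\perp$ has dimension at most $\dim X-1$. So the Levi form is not positive definite, and the claim follows.

Since $H+tF$ is big for large $t$, the class $H-l\varepsilon F$ is not pseudo-effective. By~\cite{BDPP} it has negative degree on a covering family of curves in $X$. These curves dominate $B$, as $H$ is nef on the fibres of $X\to B$. Base change to the normalisation of a general one, which meets $X^\circ$. The tautological differential gives an effective divisor of class $l(K+R)+f^*H$ with horizontal part $\sum lu_jx_j$. Dividing by $l$ gives the result.
\end{proof}

\section{Balanced curves with few collisions}\label{sec:balanced}

From now on $g\geq5$. Put
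\[
\kappa(s)=4g-4-\frac{s^2}{1+s}.
\]
By Proposition~\ref{prop:two} there are $s_0\in(0,1]$ and $c_0>0$ such that, for $0\leq s\leq s_0$, both functionals
\begin{equation}\label{eq:nefpair}
(\psi_1,\psi_2,12\lambda)\longmapsto\Big(\frac1{1+s},\ 1\pm c_0,\ \kappa(s)\Big)
\end{equation}
are nef curves on $\M_{g,2}$.

\subsection{One large zero}
We first construct differentials with one zero of weight $s$, all other zeros having negligible weight. The semistability argument is in the spirit of Cornalba and Harris~\cite{CH}.

\begin{prop}\label{prop:start}
For every rational $s\in[0,s_0]$ there is a test sequence with one section $\sigma$, along which
\[
K\cdot\sigma\to\frac1{1+s},\qquad K^2\to\kappa(s),\qquad K\equiv s\sigma+E+F .
\]
Here $E$ is an effective $\QQ$-divisor whose largest horizontal coefficient tends to zero.
\end{prop}

\begin{proof}
Let $\alpha$ be the nef curve on $\M_{g,1}$ with $\alpha(\psi)=1/(1+s)$ and $\alpha(12\lambda)=\kappa(s)$. Regard $\pi:\Cu^2\to\M_{g,1}$ as the universal curve, with $K=K_2$ and section $\sigma=\Delta_{12}$. For divisor classes on $\Cu^2$ put $D\cdot D'=\alpha(\pi_*(DD'))$, and write $\alpha(L)F$ for $\pi^*L$. With $N=K-s\sigma-F$, a direct calculation gives
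\[
N^2=N\cdot\sigma=0,\qquad N\cdot F=2g-2-s,\qquad\sigma^2=-\frac1{1+s}.
\]
Every class can be written as $pN+q\sigma+rF$. On its restriction to $\M_{g,2}$ the functionals \eqref{eq:nefpair} take the values $r\pm c_0p$. Hence
\begin{equation}\label{eq:rp}
r\geq c_0|p|\qquad\text{for every effective class.}
\end{equation}

Let $T^\circ$ be the level three cover of $\M_{g,1}$, and let $T$ be a smooth projective compactification mapping to $\Mb_{g,1}$. Then $\alpha$ defines a movable class on $T$: restrict a divisor to $T^\circ$, push it forward, apply $\alpha$ and divide by the degree of the cover. Slopes depend only on the restriction to $T^\circ$ and are invariant under the deck group.

Let $l$ be large and divisible. Let $\mathcal V\subset\pi_*\omega^l$ be the saturated subsheaf on $T$ of differentials vanishing to order $ls$ along $\sigma$. By Grothendieck--Riemann--Roch its slope is $l+O(1)$. Let $\mathcal V'\subset\mathcal V$ be the largest subsheaf of maximal slope, and write this slope as $l\eta$. Then $\eta\geq1-O(1/l)$.

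By uniqueness, $\mathcal V'|_{T^\circ}$ is invariant under the deck group. So its fixed divisor, as a system of sections of $l(K-s\sigma)$, descends to an effective divisor $lW$ on $\Cu^2$. Write $W=pN+q\sigma+rF$. Let $M=l(K-s\sigma-W)$ be the moving part, and $m$ its degree on the fibres.

Evaluation gives a non-zero map $\mathcal V'\to\sigma^*M$. Next work over the open subset of $T^\circ$ where $\mathcal V'$ is locally free. The two universal divisors on the curve over $\PP(\mathcal V')\times_{T^\circ}\PP(\mathcal V')$ have no common component. Their intersection pushes forward to an effective divisor in the class of $\OO(m,m)\otimes\OO(\pi_*M^2)$. This is a non-zero map $\Sym^m\mathcal V'\otimes\Sym^m\mathcal V'\to\OO(\pi_*M^2)$. By Section~\ref{sec:mov} we get $M\cdot\sigma\geq l\eta$ and $M^2\geq2ml\eta$. With $u=1-\eta-r$ these inequalities read
\[
u+\frac q{1+s}\geq0,\qquad \frac{2m}{l}\,u\geq\frac{q^2}{1+s}.
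\]
Together they force $u\geq0$. Since $u+r=1-\eta\leq O(1/l)$, it follows from \eqref{eq:rp} that $u,r,p,q\to0$ and $\eta\to1$ as $l\to\infty$. In particular the degree of $W$ on the fibres tends to zero, and $\mathcal V'$ has rank at least two.

Let $Z$ be a resolution of the closure in $\PP(\pi_*\omega^l)$ of the general fibres of $\PP(\mathcal V')$. Let $H$ be the pullback of $\OO(1)$. Consider the classes $tH+D$ on $Z$, with $D$ pulled back from $T$. Some of them are big. By Section~\ref{sec:mov}, none of those with $\alpha(D)<tl\eta$ is big. Separating this convex set from the big cone gives a movable class $\beta$ on $Z$ with
\[
\beta\cdot D=\alpha(D),\qquad\beta\cdot H=-l\eta .
\]

Approximate $\beta$ by positive rational combinations of very general members of covering families. This gives a test sequence with the required limits of $K\cdot\sigma$ and $K^2$. Along it, the tautological differential gives $K\equiv s\sigma+E+\eta F$ with $E$ effective. By Bertini's theorem, the horizontal coefficients of $E$ are at most $1/l$ plus the degree of $W$ on the fibres. Now let $l\to\infty$ and take a diagonal sequence.
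\end{proof}

\subsection{Prescribing the other zeros}
Let $k\geq4$ be rational and put $\rho=1-1/k$. The next lemma replaces a set of small zeros by general points with prescribed small weights, at the cost of a factor $\rho$.

\begin{lem}\label{lem:replace}
Suppose that along a test sequence with sections $\sigma,y_i$ we have
\[
K\equiv s\sigma+\sum w_iy_i+E+\eta F .
\]
Here $E$ is an effective $\QQ$-divisor with horizontal coefficients at most $1/k$, in which the coefficient of $\sigma$ tends to zero. Put $s'=\rho(1+s)-1$, and let $a_j\in(0,1/k)$ satisfy $s'+\rho\sum w_i+\sum a_j=2g-2$. After base changes and passage to a subsequence, we can add sections $x_j$ so as to obtain a test sequence along which
\[
K\equiv s'\sigma+\sum\rho w_iy_i+\sum a_jx_j+V+\rho\eta F,
\]
with $V$ effective and vertical.
\end{lem}

\begin{proof}
Put $R=(k-1)E+c\sigma$. The rational numbers $c$ are chosen to tend to $1$ so slowly that the coefficient of $\sigma$ in $R$ stays below $1$. Apply Proposition~\ref{prop:zeros} with $u_j\to ka_j$ and rational $\varepsilon\to0$. Eliminating $E$ and dividing by $k$ gives the stated relation.

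Since $K$ is nef, the relation bounds the numbers $K\cdot x_j$. The Hodge index theorem, applied to $K-(g-1)(x+x')$, then bounds the intersection of any two sections $x,x'$. So a subsequence converges.

It remains to choose $Y$. Enumerate the proper closed subsets of the new fibre power that are defined over $\QQ$. Each has nowhere dense preimage for almost all members of the original sequence. For the $\ell$th member, let $Y$ be the union of those among the first $\ell$ preimages which are nowhere dense.
\end{proof}

\begin{prop}\label{prop:curves}
There are constants $0<A_1\leq A_0\leq1/2$ and $C\geq1$, depending only on $g$, with the following property. Let $a_0,\dots,a_m$ be positive rational numbers with sum $2g-2$, such that $a_0\leq A_0$ and $a_i\leq A\leq A_1$ for $i\geq1$. Let $t_i\geq a_i$, for $i\geq1$, be real numbers with $\sum(t_i-a_i)\leq1$. Then there is a nef curve $\gamma$ on $\Cu^{\{0,\dots,m\}}$, balanced with weights $a_i$ and degree at least $1/2$, such that
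\[
\gamma(\Delta_{0i})=0\quad\text{for all }i\geq1,\qquad\sum_{1\leq i<j}t_it_j\,\gamma(\Delta_{ij})\leq CA .
\]
\end{prop}

\begin{proof}
Choose a rational $k$ with $3A\leq1/k\leq4A$ and put $s=(1+a_0)\rho^{-2}-1$. Take $A_0=s_0/2$, and take $A_1$ so small that $k\geq4$ and $s\leq s_0$.

Call $i\geq1$ \emph{heavy} if $t_i>2a_i$, and \emph{light} otherwise. The sum of the $t_i$ over heavy $i$ is at most $2$. For heavy $i$ put $r_i=\lfloor t_i/a_i\rfloor$, so that $r_ia_i\leq t_i\leq2r_ia_i$.

Start with the sequence of Proposition~\ref{prop:start} and apply Lemma~\ref{lem:replace} twice. In the first step we introduce, for each heavy $i$, a set of $r_i$ sections of weight $a_i/\rho$, called the \emph{copies} of $i$. The copies have total weight at most $8/3$. We make up the remaining weight with further sections of weight less than $1/k$. Let $\gamma_1$ be the limit.

In the second step we keep $\sigma$ and one copy of each heavy $i$. All other sections, with their weights, go into $E$ together with the vertical divisor. We replace them by sections of weight $a_j$ for the light $j$. Let $\gamma_2$ be the limit. It has weights $a_0,\dots,a_m$, and it agrees with $\gamma_1$ on the sections that were kept.

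By Lemma~\ref{lem:limit}, for $e=1,2$ the curve $\gamma_e$ is nef and balanced, of some degree $\eta_e\geq\rho^e$. Write $w_x$ for its weights. We have $1+w_\sigma=\rho^e(1+s)$, so \eqref{B1} for $\sigma$ reads
\[
\rho^e=\eta_e+\sum_{x\neq\sigma} w_x\,\gamma_e(\Delta_{\sigma x}).
\]
Hence $\eta_e=\rho^e\geq1/2$, and $\gamma_e(\Delta_{\sigma x})=0$ for all $x$. Substituting \eqref{B1} into \eqref{B2} gives
\[
\kappa(s)=\rho^e\Big(4g-4-\sum_x\frac{w_x^2}{1+w_x}\Big)+\sum_{\{x,y\}}w_xw_y\Big(\frac1{1+w_x}+\frac1{1+w_y}\Big)\gamma_e(\Delta_{xy}).
\]
Since $0<w_\sigma\leq s$ and the other weights are less than $1/k$, the first bracket is at least $\kappa(s)-2g/k$. The second bracket is at least $1$. Therefore
\begin{equation}\label{eq:energy}
\sum_{\{x,y\}}w_xw_y\,\gamma_e(\Delta_{xy})\leq\frac{10g}k .
\end{equation}

Let $\gamma$ be the average of $\gamma_2$ over all choices of the copies that are kept. We estimate $\sum t_it_j\gamma(\Delta_{ij})$. Pairs of light indices contribute at most $40g/k$, by \eqref{eq:energy} for $\gamma_2$. Pairs of heavy indices contribute at most $40g/k$, by \eqref{eq:energy} for $\gamma_1$ and the inequality $t_i/r_i\leq2a_i$.

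For the mixed pairs, let $x$ be the chosen copy of a heavy $i$. Put $\mu_x=\sum_{y\neq x}w_y\gamma_1(\Delta_{xy})$, with the weights of the first step. Comparing \eqref{B1} for $\gamma_1$ and $\gamma_2$ gives
\[
\sum_{j\neq i}a_j\,\gamma_2(\Delta_{ij})=(1+a_i)\gamma_1(K_x)-\rho^2\leq\rho+\mu_x-\rho^2\leq\mu_x+\frac1k .
\]
Multiply by $2t_i$, average over $x$ and sum over heavy $i$. By \eqref{eq:energy}, the mixed pairs contribute at most $4\sum_xw_x\mu_x+4/k\leq(80g+4)/k$. As $1/k\leq4A$, we may take $C=700g$.
\end{proof}

\section{Degeneration to the diagonals}\label{sec:diag}

Let $a_1,\dots,a_n$ be positive rational numbers with sum $2g-2$, and let $e_1,\dots,e_n$ be positive rational numbers. We assume that
\begin{equation}\label{eq:assume}
\Theta_a-\sum e_iK_i\quad\text{restricts to an effective $\QQ$-divisor class on }\Mgn,
\end{equation}
and derive a contradiction when all $a_i$ are small. Some positive multiple $\mathcal L$ of this class is then a line bundle on $\Cu^n$ with a non-zero rational section $\varphi$ whose poles lie on the diagonals.

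\subsection{Pole orders}
Let $\Pi$ be a partition of $\{1,\dots,n\}$. A block $S$ has \emph{weight} $a_S=\sum_{i\in S}a_i$, and we put $b_S=1+a_S$. The locus where the points in each block coincide is a copy of $\Cu^\Pi$. On it, $\Theta_a$ restricts to the theta class with weights $a_S$.

Work near a point of $\M_{g,\Pi}\subset\Cu^\Pi$. For each block choose an index $i_S\in S$ and a relative local coordinate $z$ on the curve. Put $\xi_i=z(x_i)-z(x_{i_S})$ for $i\in S$. Trivialise $\mathcal L$ and, for large $M$, write
\[
\varphi=\frac{\phi}{\prod_S\prod_{i<j\in S}(\xi_i-\xi_j)^M}
\]
with $\phi$ holomorphic. Expand $\phi$ as a power series in the $\xi_i$. To each monomial that occurs we attach the \emph{exponent} $\alpha\in\mathbb Z^\Pi$, where $\alpha_S$ is $M\binom{|S|}2$ minus the degree of the monomial in the variables of $S$. Define
\[
\Phi(\Pi)=\max_\alpha\sum_{S\in\Pi}\frac{\alpha_S}{b_S}.
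\]
This is the pole order of $\varphi$ for the monomial valuation that gives weight $1/b_S$ to the variables of $S$. It does not depend on the choices. The partition into singletons has $\Phi=0$.

Suppose we break some blocks of $\Pi$ into singletons. Regrouping the same power series shows that the new value of $\Phi$ is the maximum, over the same exponents, of the sum over the remaining blocks. Hence $\Phi$ is subadditive: if the blocks of $\Pi$ with more than one element are distributed among partitions $\Pi_j$, whose other blocks are singletons, then
\begin{equation}\label{eq:subadd}
\Phi(\Pi)\leq\sum_j\Phi(\Pi_j).
\end{equation}

Write $\Pi_{ST}$ for the partition obtained by merging the blocks $S$ and $T$.

\begin{prop}\label{prop:growth}
Let $\gamma$ be a nef curve on $\Cu^\Pi$, balanced with weights $a_S$ and degree $\eta>0$. Then
\[
\eta\,\Phi(\Pi)<\sum_{\{S,T\}}b_{S\cup T}\,\gamma(\Delta_{ST})\,\big(\Phi(\Pi_{ST})-\Phi(\Pi)\big).
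\]
\end{prop}

\begin{proof}
Choose an exponent $\alpha$ attaining the maximum. No other exponent is at least $\alpha$ in every coordinate. So the part of $\varphi$ with exponent $\alpha$ is a well-defined $\mathcal L$-valued rational function on the normal bundle of $\Cu^\Pi$, which is $\bigoplus_SK_S^{-1}\otimes(\CC^S/\CC)$. Evaluate it at fixed general vectors of the spaces $\CC^S/\CC$. We obtain a non-zero section of $\mathcal L-\sum\alpha_SK_S$ that is regular on $\M_{g,\Pi}$.

Let $p_{ST}\in\mathbb Z$ be the pole order of this section along $\Delta_{ST}$. Then $\mathcal L-\sum\alpha_SK_S+\sum p_{ST}\Delta_{ST}$ is effective on $\Cu^\Pi$. The curve $\gamma$ vanishes on the theta class and is positive on each $K_S$, so $\gamma(\mathcal L)<0$. Thus $\sum\alpha_S\gamma(K_S)<\sum p_{ST}\gamma(\Delta_{ST})$. By \eqref{B1} this says
\begin{equation}\label{eq:step}
\eta\,\Phi(\Pi)<\sum_{\{S,T\}}\Big(p_{ST}-\frac{a_T\alpha_S}{b_S}-\frac{a_S\alpha_T}{b_T}\Big)\gamma(\Delta_{ST}).
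\end{equation}

Now expand $\varphi$ near a general point of $\Cu^{\Pi_{ST}}$. As normal coordinates use the $\xi_i$ of $\Pi$ together with $\zeta=z(x_{i_S})-z(x_{i_T})$. The denominator acquires the factors $(\zeta+\xi_i-\xi_j)^M$ for $i\in S$ and $j\in T$. By the definition of $p_{ST}$, the numerator contains a monomial which has exponent $\alpha$ in the $\xi_i$ and degree $M|S||T|-p_{ST}$ in $\zeta$. Therefore
\[
\Phi(\Pi_{ST})\geq\Phi(\Pi)-\frac{\alpha_S}{b_S}-\frac{\alpha_T}{b_T}+\frac{\alpha_S+\alpha_T+p_{ST}}{b_{S\cup T}}.
\]
Since $b_{S\cup T}=b_S+a_T=b_T+a_S$, the bracket in \eqref{eq:step} is at most $b_{S\cup T}(\Phi(\Pi_{ST})-\Phi(\Pi))$.
\end{proof}

\subsection{Iteration}
Let $A_0,A_1,C$ be as in Proposition~\ref{prop:curves}, and assume that all $a_i\leq A_0$. Let $Q\geq0$ be the maximum of $\Phi$ over the partitions all of whose blocks have weight at most $A_0$.

\begin{prop}\label{prop:decay}
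For every $\theta>0$ there is an $A(\theta)\in(0,A_0]$, depending only on $g$ and $\theta$, with the following property. If one block of $\Pi$ has weight at most $A_0$ and all the others have weight at most $A(\theta)$, then $\Phi(\Pi)<\theta Q$.
\end{prop}

\begin{proof}
Fix the first block $S_0$, and consider only partitions that contain it. For such a partition and $\tau>0$ put
\[
t_S(\tau)=\frac{e^{\tau a_S}-1}{\tau},\qquad Y_\Pi(\tau)=\sum_{S\neq S_0}\big(t_S(\tau)-a_S\big)=\sum_{S\neq S_0}\sum_{j\geq2}\frac{\tau^{j-1}a_S^j}{j!}.
\]
Define $\tau=\tau(\Pi)$ by $Y_\Pi(\tau)=1$, and write $t_S=t_S(\tau)$. This number measures how fine the partition is. We need three properties.
\begin{enumerate}
\item[(i)] For $S\neq S_0$ we have $a_S\leq\log(1+2g\tau)/\tau$. This holds because $t_S\leq2g$.
\item[(ii)] If $a_S\leq A$ for all $S\neq S_0$, then $\tau\geq1/(2gA)$. This holds because $Y_\Pi(x)\leq2gAx$ for $x\leq1/A$.
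\item[(iii)] For $S,T\neq S_0$, the number $\tau'=\tau(\Pi_{ST})$ satisfies
\[
\tau/4\leq\tau'\leq\tau,\qquad\log\tau-\log\tau'\leq\tau\,t_St_T .
\]
\end{enumerate}
To see (iii), note that $Y_{\Pi_{ST}}(\tau)=1+\tau t_St_T$ and that $Y_{\Pi_{ST}}(x)/x$ is increasing. This gives $1\leq\tau/\tau'\leq1+\tau t_St_T$. Since $a_S+a_T\leq2\max(a_S,a_T)$, a termwise comparison gives $Y_{\Pi_{ST}}(\tau/4)\leq Y_\Pi(\tau)$, and so $\tau'\geq\tau/4$.

Choose $\tau_0\geq4g$, depending only on $g$, such that the bound in (i) is at most $A_1$ whenever $\tau\geq\tau_0/4$. Put
\[
c=\frac1{16C},\qquad h(\tau)=\Big(\frac{\log\tau_0}{\log\tau}\Big)^{c}.
\]
If $\tau_0/4\leq\tau(\Pi)\leq\tau_0$, then all blocks have weight at most $A_0$, and so $\Phi(\Pi)\leq Q\leq Qh(\tau)$. We claim that
\begin{equation}\label{eq:claim}
\Phi(\Pi)<Q\,h(\tau(\Pi))\qquad\text{whenever }\tau(\Pi)>\tau_0 .
\end{equation}

We argue by induction on the number of blocks. By (iii), the previous observation and the inductive hypothesis, $\Phi(\Pi_{ST})\leq Qh(\tau')$ for all $S,T\neq S_0$. Since $\log\tau'\geq\frac12\log\tau$, property (iii) also gives
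\[
\frac{h(\tau')}{h(\tau)}\leq1+c\,\frac{\log\tau-\log\tau'}{\log\tau'}\leq1+\frac{2c\,\tau}{\log\tau}\,t_St_T .
\]
Apply Proposition~\ref{prop:curves} to the weights $a_S$ and the numbers $t_S$, with $S_0$ as the distinguished index and
\[
A=\frac{\log(1+2g\tau)}\tau\leq\frac{2\log\tau}\tau .
\]
The resulting curve $\gamma$ vanishes on every $\Delta_{S_0T}$, and $b_{S\cup T}\leq2$ for the other pairs. If $\Phi(\Pi)\geq Qh(\tau)$, then Proposition~\ref{prop:growth} gives
\[
\frac12\,Qh(\tau)<Qh(\tau)\,\frac{4c\,\tau}{\log\tau}\sum_{\{S,T\}}t_St_T\,\gamma(\Delta_{ST})\leq8cC\,Qh(\tau)=\frac12\,Qh(\tau).
\]
This contradiction proves \eqref{eq:claim}. As $h(\tau)\to0$ for $\tau\to\infty$, the proposition follows from (ii).
\end{proof}

\begin{prop}\label{prop:final}
There is an $A'>0$, depending only on $g$, such that \eqref{eq:assume} is false whenever all $a_i\leq A'$.
\end{prop}

\begin{proof}
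Put $A=A(1/2)$, $\theta=A/4g$ and $A'=\min(A,A(\theta))$. Let $\Pi$ attain the maximum $Q$. Let $S_1,\dots,S_r$ be its blocks of weight greater than $A$, so that $r\leq2g/A$.

Let $\Pi_0$ be obtained from $\Pi$ by breaking these blocks into singletons. For $j\geq1$ let $\Pi_j$ consist of $S_j$ and singletons. Proposition~\ref{prop:decay} gives $\Phi(\Pi_0)<Q/2$, and $\Phi(\Pi_j)<\theta Q$ for $j\geq1$. By \eqref{eq:subadd},
\[
Q=\Phi(\Pi)<\frac Q2+r\theta Q\leq Q,
\]
which is absurd.
\end{proof}

\subsection{The effective cone}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Sufficiency was shown in Section~\ref{sec:test}. Put $\epsilon(g)=A'/7$, so that $\sqrt{1+12c_i}-1<A'$. Suppose that $\sum c_i\psi_i-\lambda$ is pseudo-effective and that \eqref{GB} fails. Both conditions persist if we add marked points with $c_i=0$, so we may assume $nA'>2g-2$.

We can then choose rational numbers $a_i$ with sum $2g-2$ and
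\[
\sqrt{1+12c_i}-1<a_i<A' .
\]
There is an effective rational class $\sum c_i'\psi_i-\lambda$ so close to the given one that all $e_i=a_i^2+2a_i-12c_i'$ are positive. Then \eqref{eq:assume} holds, contrary to Proposition~\ref{prop:final}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Take $n$ so large that $a_i=(2g-2)/n$ satisfies $a_i^2+2a_i<12\epsilon(g)$.

(1) The second class in the statement is a positive multiple of $\Theta_a$. By Theorem~\ref{thm:main} it spans a boundary ray of the invariant cone. The class $\lambda$ is effective. The product $\psi_2\cdots\psi_n$ on a general fibre of $\Mgnb\to\Mb_g$ is a nef curve that vanishes on $\lambda$ and on all boundary divisors, and it is positive on $\sum\psi_i$. So $\lambda$ spans the other boundary ray.

(2) Let $D$ be the sum of $\overline\Theta_a$ and all the boundary divisors. Every class near $D$ is of the form $t'\overline\Theta_{a'}+u\psi_1$ plus an effective boundary divisor, with $(t',a',u)$ near $(1,a,0)$. The stated inequality is equivalent to $u\geq0$. If it holds, the class is pseudo-effective by Section~\ref{sec:test}. If it fails, the restriction of the class to $\Mgn$ is not pseudo-effective, by Theorem~\ref{thm:main}.

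(3) The left side of \eqref{GB} is strictly concave. So, for $a'$ near $a$, the supporting hyperplane of $\Eff(\Mgn)$ at $\Theta_{a'}$ meets the cone only in the ray through $\Theta_{a'}$. This holds near that ray by Theorem~\ref{thm:main}, and then everywhere by convexity. The preimage of the hyperplane cuts out a face of $\Eff(\Mgnb)$ containing $\overline\Theta_{a'}$. Some extremal ray of this face restricts to the ray through $\Theta_{a'}$. Distinct $a'$ give distinct rays.
\end{proof}

\begin{rem}
For $n=(2k-1)(g-1)$, the locus where $h^0(kK_C-\sum x_i)>0$ is a divisor in $\Mgn$ of class $k\sum\psi_i-(6k^2-6k+1)\lambda$. For $g\geq5$ and large $k$, Theorem~\ref{thm:cone} says that we can subtract $\lambda/2$ from this class, and no more, without leaving $\Eff(\Mgn)$.
\end{rem}

\end{document}
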